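\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\pl}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{{\bf 1}}

\title[Neck pinches and neck openings]{Lagrangian mean curvature flow through neck pinches and neck openings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_+$ and $L_-$ be conjugate flat Lagrangian sections of a flat Calabi-Yau torus of complex dimension $n\geq2$. We study the mean curvature flow of their symmetric convex connected sums, with any number of necks. We show that the flow has a unique continuation for all time, along which necks pinch off and double points open into necks, as predicted by Joyce. It is constructed from the line bundle mean curvature flow of Jacob and Yau by adding a vortex term, and its potential solves an obstacle problem. We prove convergence from all admissible initial data, to a connected special Lagrangian in the stable case and to $L_+\cup L_-$ otherwise.
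\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that special Lagrangians in a Calabi-Yau manifold correspond to stable objects in the derived category of its mirror. In the semi-flat model of Leung-Yau-Zaslow \cite{LYZ}, a Lagrangian section corresponds to a metric on a line bundle, and it is special exactly when the metric solves the deformed Hermitian-Yang-Mills equation. Jacob and Yau \cite{JY} began the analysis of this equation. They introduced the line bundle mean curvature flow, and asked how its convergence is related to stability, with the conjecture of Thomas-Yau \cite{TY} in mind. For line bundles of supercritical phase, existence is now well understood \cite{CJY,Ch}.

The basic objects in the Thomas-Yau conjecture, however, are connected sums, which are mirror to complexes of line bundles. Their flow can become singular, and Neves \cite{N} showed that singularities are not exceptional. Joyce \cite{J} conjectured that the flow can nevertheless be continued for all time, and that it converges to a union of special Lagrangians determined by a Harder-Narasimhan filtration. The two simplest surgeries in his program are the \emph{neck pinch}, which creates a double point carrying a bounding cochain, and the \emph{opening of a neck}, which takes place when the energy of that cochain drops to zero.

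Lotay-Oliveira \cite{LO} continued the flow through neck pinches, and proved convergence, for circle-invariant Lagrangians in complex dimension two. There the problem reduces to a flow of plane curves. The other results known to us treat one singularity at a time \cite{BM,LSS,Sz,SS}, or glue in small necks when the phases of the summands are equal or nearly equal \cite{Le,STW}. In this paper we construct the flow, with both surgeries, and determine its limit for an infinite dimensional class of Lagrangians in every dimension $n\geq2$. They have no continuous symmetry, need not be almost calibrated, and need not be close to a special Lagrangian.

We now set up the problem. Fix lattices $\Lambda,M\subset\R^n$ and a positive definite symmetric matrix $Q$ with $Q\Lambda\subset M$. Consider the flat Calabi-Yau torus
\[
X=\C^n/\{\lambda+i(Q\lambda+2m):\lambda\in\Lambda,\ m\in M\},
\]
with coordinates $x+iy$. Conjugation $\sigma(x,y)=(x,-y)$ acts on $X$ and fixes the planes $\{y=m\}$, $m\in M$. It exchanges the Lagrangian tori $L_\pm=\{y=\pm Qx\}$, which meet in $N=[M:Q\Lambda]$ points. For a symmetric matrix $A$ with eigenvalues $\lambda_j$, put
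\[
\Theta(A)=\sum_j\arctan\lambda_j,\qquad \theta_Q=\Theta(Q),\qquad q(x)=\tfrac12Qx\cdot x.
\]
The phase of $L_+$ is $\theta_Q$, and that of $L_-$ with reversed orientation is $\pi-\theta_Q$. The stability inequality for their connected sum is $\theta_Q<\pi/2$.

Choose real \emph{weights} $b_m$, depending only on the class of $m$ in $M/Q\Lambda$, and define
\[
\ell_m(x)=m\cdot x-\tfrac12Q^{-1}m\cdot m-b_m,\qquad \tau=\max_{m\in M}\ell_m.
\]
A \emph{potential} is a convex function $u\geq\tau$ on $\R^n$ such that $u-q$ is $\Lambda$-periodic. It is \emph{admissible} if, for some $\delta>0$, we have $\Theta(D^2u)\geq\delta$ almost everywhere on $\{u>\tau\}$. The graph $\mathcal G(u)$ of the subdifferential of $u$ descends to a Lipschitz Lagrangian torus in $X$. Its \emph{double} is the integral cycle
\[
\Gamma(u)=\mathcal G(u)-\sigma_*\mathcal G(u),
\]
which is homologous to $L_+-L_-$. Over the compact convex set $K_m=\{u=\ell_m\}$ the two graphs cancel. If $K_m$ has interior points, the remaining sheets are joined along $\pl K_m\times\{m\}$, and we say that the $m$-th neck is \emph{open}. Up to periodicity there are $N$ necks.

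For example, $\Gamma(q+C)=L_+-L_-$, while $\Gamma(\tau)$ is a piecewise linear lift of the tropical hypersurface defined by $\tau$. Lagrange surgery of $L_+$ and $L_-$ with a convex profile is also the double of an admissible potential, and the weights record the sizes of the necks.

Our flow is the solution of the obstacle problem
\begin{equation}\label{informal}
u\geq\tau,\qquad u_t=\Theta(D^2u)-\frac\pi2\quad\text{on }\{u>\tau\},
\end{equation}
in the sense of Definition \ref{flowdef}. We write $\Gamma_t=\Gamma(u(\cdot,t))$.

\begin{thm}\label{main}
Every admissible potential is the initial value of a unique flow, defined for all $t\geq0$. The cycles $\Gamma_t$ are continuous in $t$, and the following hold.
\begin{enumerate}
\item[(i)] The set $I_m$ of times $t>0$ at which the $m$-th neck is open is an open set. Hence $\Sigma=\bigcup_m\pl I_m$ is closed and nowhere dense in $(0,\infty)$.
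\item[(ii)] On $(0,\infty)\setminus\Sigma$, the family $\Gamma_t$ is a smooth mean curvature flow of closed immersed Lagrangians. Its self-intersections are transverse double points, one for each neck that is not open.
\item[(iii)] At a time $t\in\Sigma$, the flow is smooth away from the sets $K_m(t)\times\{m\}$ with $t\in\pl I_m$. These are convex sets of dimension at most $n-1$.
\end{enumerate}
\end{thm}

At a double point, the number $\min(u-\ell_m)$ plays the role of the energy of Joyce's bounding cochain. Its time derivative is half the difference of the Lagrangian angles of the two sheets, and the neck can open only when it vanishes. Thus the single inequality $u\geq\tau$ encodes both surgeries. Our second result shows that stability alone decides whether the limit splits.

\begin{thm}\label{limit}
Let $\Gamma_t$ be the flow of an admissible potential $u_0$.
\begin{enumerate}
\item[(i)] If $\theta_Q<\pi/2$, then $\Gamma_t$ converges as a current to a connected, smoothly immersed special Lagrangian $\Gamma_\infty$, which depends on the weights but not on $u_0$. For almost every choice of weights, $\Sigma$ is bounded and the convergence is smooth. If $N=1$, this is so for all weights, and $\Gamma_\infty$ is embedded.
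\item[(ii)] If $\theta_Q=\pi/2$, then $\Gamma_t$ converges as a current to $L_+-L_-$.
\item[(iii)] If $\theta_Q>\pi/2$, then no neck is open after some finite time, and $\Gamma_t$ converges smoothly to $L_+\cup L_-$.
\end{enumerate}
\end{thm}

Both surgeries do occur, and for monotone data there are at most $N$ of them.

\begin{thm}\label{surgeries}
\begin{enumerate}
\item[(i)] Let $\theta_Q<\pi/2$ and $u_0=q+C>\tau$, so that $\Gamma_0=L_+-L_-$. Then $\Sigma$ has between $1$ and $N$ elements. At each of them a neck opens, and it stays open.
\item[(ii)] Let $u_0=\tau$. Then $\Sigma$ has at most $N$ elements. At each of them a neck closes, and it stays closed.
\item[(iii)] Let $N=1$ and $\theta_Q<\pi/2$. There are smooth embedded doubles whose neck pinches off, and opens again at a later time.
\end{enumerate}
\end{thm}

These results do not settle Joyce's conjecture in general. The reflection symmetry and the convexity are both essential to the proof. For non-monotone data we do not prove that $\Sigma$ is discrete, as Joyce expects. We do not identify the blow-up models at singular times, and we make no claims about the Fukaya category.

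Several ideas come from earlier work. Lagrangian lifts of tropical hypersurfaces are due to Matessi \cite{Ma} and Hicks \cite{H}, and Li \cite{Li} built the special Lagrangian pair of pants by reflecting a convex solution. Our use of convexity follows Smoczyk-Wang \cite{SW} and Jacob-Yau \cite{JY}, together with the rotation of Yuan \cite{Y}. The free boundary arguments adapt techniques of Caffarelli \cite{C,CS} and Kinderlehrer-Nirenberg \cite{KN}. The main difficulty is that the second derivatives of $u$ blow up along a neck, so \eqref{informal} degenerates exactly at its free boundary. Lemma \ref{key} prevents vertical walls from forming there. Lemma \ref{flat} then shows that the two sheets join smoothly, even if the neck has just been created.

Section \ref{obstacle} defines the flow and proves uniqueness. Section \ref{vortex} constructs it as a limit of smooth flows. Section \ref{necks} treats regularity at the necks and proves Theorem \ref{main}. The other two theorems are proved in Section \ref{convergence}.

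\section{The obstacle equation and uniqueness}\label{obstacle}

We first pass to coordinates in which the equation is uniformly parabolic. The \emph{envelope} of a convex function $u$ is
\[
w(\xi)=\min_x\Big\{u(x)+\tfrac12|\xi-x|^2\Big\}.
\]
It is a $C^{1,1}$ function with $0\leq D^2w\leq I$, and it has the same minimum and the same minimizers as $u$. The map
\begin{equation}\label{param}
\xi\longmapsto(x,y)=(\xi-\nabla w(\xi),\nabla w(\xi))
\end{equation}
is a bi-Lipschitz parametrization of the graph of the subdifferential of $u$, and $u(x)=w(\xi)-\frac12|y|^2$.

The envelope of $q$ is $\hat q(\xi)=\frac12Q(I+Q)^{-1}\xi\cdot\xi$, and that of $\ell_m$ is $\psi_m=\ell_m-\frac12|m|^2$. Put $\psi=\max_m\psi_m$. The envelope of $u-\ell_m$ is $(w-\psi_m)(\cdot+m)$. Consequently, if $u$ is a potential, then $w-\hat q$ is periodic for the lattice $(I+Q)\Lambda$, and
\[
w\geq\psi,\qquad \{w=\psi_m\}=K_m+m.
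\]
These contact sets are disjoint, since $\nabla w=m$ on $K_m+m$.

Let $\mu_j\in[0,1]$ be the eigenvalues of $D^2w$. The tangent plane of the graph makes the angles
\[
a_j=\arctan\frac{\mu_j}{1-\mu_j}=\frac\pi4+\arctan(2\mu_j-1)\in[0,\tfrac\pi2]
\]
with $\R^n$. Its Lagrangian angle is $F(D^2w):=\sum_ja_j$, which equals $\Theta(D^2u)$ where $u$ is twice differentiable. In a basis diagonalizing $D^2w$, the derivative $F^{ij}$ of $F$ is diagonal, with
\begin{equation}\label{Fjj}
F^{jj}=\frac1{\mu_j^2+(1-\mu_j)^2}\in[1,2].
\end{equation}
Hence, for matrices $A,A'$ between $0$ and $I$,
\begin{equation}\label{linearize}
F(A)-F(A')=a^{ij}(A-A')_{ij}\qquad\text{with }I\leq(a^{ij})\leq2I.
\end{equation}

\begin{defn}\label{flowdef}
A \emph{flow} is a family of potentials $u(\cdot,t)$, uniformly Lipschitz in $t$, whose envelopes satisfy
\begin{equation}\label{flow}
w_t=F(D^2w)-\frac\pi2\one_{\{w>\psi\}}\qquad\text{almost everywhere.}
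\end{equation}
\end{defn}

On $\{w=\psi\}$ both sides vanish almost everywhere, so the equation is a condition on $\{w>\psi\}$ only. The coordinates $(\xi,y)$ are Darboux coordinates, and the graph moves with Hamiltonian $w_t$. Thus \eqref{flow} says that the part of the graph which survives in the double moves by mean curvature.

We use freely the maximum principles and the Krylov-Safonov estimates for strong solutions of linear equations with coefficients as in \eqref{linearize}; see \cite[Chapter VII]{Lb} and \cite[Chapter 9]{GT}.

\begin{lem}\label{comparison}
Let $w,w'$ be Lipschitz in $t$, with Hessians between $0$ and $I$, and with $w-w'$ periodic. Suppose that almost everywhere on $\{w>w'\}$,
\[
w_t\leq F(D^2w)-\frac\pi2,\qquad w'_t\geq F(D^2w')-\frac\pi2.
\]
If $w\leq w'$ at $t=0$, then $w\leq w'$ for all $t$. In particular, flows preserve order, and the supremum of the distance between two flows is non-increasing. A flow is determined by its initial value.
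\end{lem}

\begin{proof}
By \eqref{linearize}, $z=w-w'$ satisfies $z_t-a^{ij}z_{ij}\leq0$ almost everywhere on $\{z>0\}$, so the maximum principle applies. If $w$ and $w'$ are flows and $c\geq0$, then $\{w>w'+c\}\subset\{w>\psi\}$. The hypotheses therefore hold for the pair $w,w'+c$.
\end{proof}

We need two known regularity theorems. Both are stated together with the higher order estimates that follow from Schauder theory.

\begin{thm}[Nguyen-Yuan \cite{NY}; see also {\cite[Theorem 2.1]{CCY}}]\label{NY}
Let $\bar w$ be a smooth solution of $\bar w_t=\Theta(D^2\bar w)$ in $B_1\times(-1,0]$ with $-I\leq D^2\bar w\leq I$. Then each derivative of $D^2\bar w$ is bounded in $B_{1/2}\times(-1/4,0]$ by a constant depending only on $n$ and the order.
\end{thm}

Applied to $\bar w(\xi,t)=2w(\xi,t/2)-\frac12|\xi|^2-(n-2)\frac\pi4t$, this gives interior estimates for smooth solutions of $w_t=F(D^2w)-\pi/2$ with $0\leq D^2w\leq I$.

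\begin{thm}[Wang \cite{W}, after Savin \cite{Sa}]\label{small}
There is $\eta=\eta(n)\in(0,\frac12)$ with the following property. A continuous viscosity solution of $f_t=\Theta(D^2f)$ in $B_1\times(-1,1)$ with $|f|\leq\eta$ is smooth in $B_{1/2}\times(-\frac12,\frac12)$. Each of its derivatives is bounded there by a constant depending only on $n$ and the order.
\end{thm}

\section{The vortex flow and existence}\label{vortex}

Fix an admissible potential $u_0$, with constant $\delta\leq\pi/2$. For $0<\ep<1$, let
\[
\tau_\ep=\ep\log\sum_{m\in M}e^{\ell_m/\ep}.
\]
This function is smooth and convex, $\tau_\ep-q$ is periodic, and $0\leq\tau_\ep-\tau\leq C\ep$. The numbers $\rho_m=e^{(\ell_m-\tau_\ep)/\ep}$ form a probability distribution on $M$, with mean $\nabla\tau_\ep$ and covariance $\ep D^2\tau_\ep$. Therefore, for every $y\in\R^n$,
\begin{equation}\label{variance}
|y-\nabla\tau_\ep|^2+\ep\Delta\tau_\ep=\sum_m\rho_m|y-m|^2\geq{\rm dist}(y,M)^2.
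\end{equation}

Choose a smooth, convex, non-increasing function $\beta$ on $\R$, with $\beta(\frac12)\geq\frac\pi2$ and $\beta=0$ on $[1,\infty)$. We consider the equation
\begin{equation}\label{vortexflow}
u_t=\Theta(D^2u)-\frac\pi2+g,\qquad g=\beta\Big(\frac{u-\tau_\ep}\ep\Big).
\end{equation}
Without $g$, and up to a constant, this is the flow of \cite{JY} for torus-invariant metrics on an ample line bundle over an abelian variety. The term $g$ is a function of the averaged norm of a theta function, much as in Bradlow's vortex equation \cite{Br}. We use this interpretation only as motivation.

As initial value we take $u_0^\ep=(1-\ep^2)\,u_0*\chi+\ep^2q$, where $\chi$ is an even mollifier supported in $B_{\ep^2}$. Then $|u_0^\ep-u_0|\leq C\ep^2$.

\begin{lem}\label{longtime}
For small $\ep$, equation \eqref{vortexflow} has a smooth solution $u=u^\ep$ for all time, with $u-q$ periodic and $D^2u>0$. Moreover
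\begin{equation}\label{ut}
(1-\ep^2)\delta-\frac\pi2\leq u_t\leq C,\qquad u\geq\tau_\ep-C\ep,
\end{equation}
where $C$ is independent of $\ep$ and $t$.
\end{lem}

\begin{proof}
Recall that $\Theta$ is increasing and concave on non-negative matrices. At a point whose distance from $\{u_0=\tau\}$ exceeds $\ep^2$, Jensen's inequality gives $\Theta(D^2u_0^\ep)\geq(1-\ep^2)\delta$. At any other point $u_0^\ep-\tau_\ep\leq C\ep^2\leq\ep/2$, so $g\geq\pi/2$. Also $u_0^\ep-\tau_\ep\geq-C\ep$ everywhere. Thus the bounds for $u_t$ hold at $t=0$.

The function $u_t$ solves
\[
\pl_tu_t=\Theta^{ij}(u_t)_{ij}+\ep^{-1}\beta'u_t,
\]
and $\beta'\leq0$, so these bounds persist. It follows that $g\leq C$. Since $\beta(s)\to\infty$ as $s\to-\infty$, we obtain the second bound in \eqref{ut}.

It remains to bound $D^2u$ from both sides on finite time intervals, with constants that may depend on $\ep$. While $u$ is convex, $\nabla(u-\tau_\ep)$ is bounded by periodicity. We have
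\[
D^2g=\ep^{-2}\beta''\,\nabla(u-\tau_\ep)\otimes\nabla(u-\tau_\ep)+\ep^{-1}\beta'\,(D^2u-D^2\tau_\ep),
\]
and hence $-C_\ep D^2u\leq D^2g\leq C_\ep I$. For a unit vector $e$, concavity gives $\pl_tu_{ee}\leq\Theta^{ij}u_{eeij}+C_\ep$. This bounds $D^2u$ from above.

The Legendre transform $v$ of $u$ has periodic Hessian and solves
\[
v_t=\Theta(D^2v)-(n-1)\frac\pi2-g(\nabla v,t).
\]
Using concavity again, and $D^2u=(D^2v)^{-1}$, we find
\[
\pl_tv_{ee}\leq\Theta^{ij}v_{eeij}-g_kv_{kee}-g_{kl}v_{ke}v_{le}\leq\Theta^{ij}v_{eeij}-g_kv_{kee}+C_\ep v_{ee}.
\]
This bounds $D^2v$ from above, and so $D^2u$ from below. The equation is therefore concave and uniformly parabolic on finite time intervals. The Evans-Krylov and Schauder estimates give long time existence.
\end{proof}

We must show that, in the limit, the force $g$ acts only on the horizontal pieces of the graph, which cancel in the double. A priori it could also act on vertical walls over $\pl K_m$. The next inequality excludes this.

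Let $w$ be the envelope of $u^\ep$, and regard all quantities as functions of $(\xi,t)$ through \eqref{param}. Then $w_t=F(D^2w)-\pi/2+g$. Put $\mathcal L=\pl_t-F^{ij}\pl_i\pl_j$.

\begin{lem}\label{key}
Let $f=u^\ep(x,t)-\tau_\ep(x)$ and $d={\rm dist}(y,M)$. Wherever $d>0$,
\[
\mathcal Lf\geq-\frac8d|\nabla f|-\frac{8\ep}{d^2}.
\]
\end{lem}

\begin{proof}
Write $f=w-\frac12|y|^2-\tau_\ep(x)$, and set $B=I-D^2w$ and $p=y-\nabla\tau_\ep(x)$. Then $\nabla f=Bp$ and $\nabla g=\ep^{-1}\beta'Bp$. Differentiating the equation gives $\mathcal Ly=\nabla g=-\mathcal Lx$. In a basis diagonalizing $D^2w$ we obtain
\[
\mathcal Lf=w_t-\sum_jF^{jj}\mu_j(1-\mu_j)-p\cdot\nabla g+\sum_jF^{jj}(1-\mu_j)^2(\tau_\ep)_{jj}.
\]
Here $F^{jj}\mu_j(1-\mu_j)=\sin a_j\cos a_j$, and both $g$ and $-p\cdot\nabla g$ are non-negative. If $s=1-\max_j\mu_j$, it follows that
\[
\mathcal Lf\geq\sum_j(a_j-\sin a_j\cos a_j)-\frac\pi2+s^2\Delta\tau_\ep.
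\]
Every term of the sum is non-negative. By \eqref{Fjj}, the largest angle $a$ satisfies $\frac\pi2-a\leq2s$ and $\sin a\cos a\leq2s$. Thus
\[
\mathcal Lf\geq-4s+s^2\Delta\tau_\ep,\qquad|\nabla f|\geq s|p|.
\]
If $|p|\geq d/2$, then $4s\leq8|\nabla f|/d$. Otherwise \eqref{variance} gives $\Delta\tau_\ep\geq d^2/(2\ep)$, and $-4s+s^2d^2/(2\ep)\geq-8\ep/d^2$.
\end{proof}

\begin{prop}\label{existence}
There is a flow $u$ with initial value $u_0$. For $t>0$, the function $u(\cdot,t)$ is $C^1$. On $\{u>\tau,\ t>0\}$, the function $u$ is smooth, with $D^2u>0$ and $\Theta(D^2u)\geq\delta$.
\end{prop}

\begin{proof}
The periodic functions $u^\ep-q$ are uniformly Lipschitz in $x$ by convexity, and in $t$ by \eqref{ut}. A subsequence of $u^\ep$ converges locally uniformly to a family of potentials $u$. The envelopes and their gradients converge locally uniformly to $w$ and $\nabla w$. So the functions of Lemma \ref{key} converge to $f=u(x,t)-\tau(x)\geq0$.

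Let $O=\{(\xi,t):t>0,\ f>0\}$, with time slices $O_t$. On a compact subset of $O$ we have $g=0$ for small $\ep$. By Theorem \ref{NY} and \eqref{ut}, $w$ is smooth on $O$, and there
\begin{equation}\label{onO}
w_t=F(D^2w)-\frac\pi2,\qquad F(D^2w)\geq\delta.
\end{equation}

We claim that $O_t$ is not empty for $t>0$. Otherwise $u(\cdot,t)=\tau$. Choose a vertex $x_0$ of $\tau$, where the subdifferential has interior points. For any $k$, there is a quadratic polynomial with Hessian $kI$ that touches $\tau$ from below near $x_0$. Regarded as constant in time, it touches $u$ from below at $(x_0,t)$. As a limit of the $u^\ep$, the function $u$ is a viscosity supersolution of $u_t=\Theta(D^2u)-\pi/2$. Hence $n\arctan k\leq\pi/2$, which is false for large $k$ because $n\geq2$.

By \eqref{onO}, $\nabla w$ is not locally constant in $O_t$, so $O_t$ meets the set $\{\nabla w\notin M\}$. This set is connected, being the complement of a locally finite union of disjoint compact convex sets. By Lemma \ref{key}, on this set $f$ is a viscosity supersolution of
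\[
f_t-\mathcal P^-(D^2f)+\frac8d|\nabla f|=0,
\]
where $\mathcal P^-$ is Pucci's minimal operator with constants $1$ and $2$. The strong minimum principle shows that $f>0$ wherever $\nabla w\notin M$ and $t>0$.

Now let $x\in K_m(t)$. Then $f=0$ at all points $x+y$, where $y$ is a subgradient of $u$ at $x$. The subdifferential is thus a convex subset of $M$ containing $m$, so it equals $\{m\}$. This proves that $u$ is differentiable on $K_m(t)$, and that $O=\{w>\psi,\ t>0\}$. By \eqref{onO}, $u$ is a flow.

It remains to prove that $0<D^2w<I$ in $O$. Over $O$ the graph is a smooth Lagrangian mean curvature flow. Let $S$ be the restriction to it of the symmetric form $\sum_jdx_j\,dy_j$. The eigenvalues of $S$ are $\sin a_j\cos a_j\geq0$. By \cite[(4.2)]{SW}, in an evolving orthonormal frame,
\[
(\pl_t-\Delta)S_{ij}=h_{pki}h_{pkl}S_{lj}+h_{pkj}h_{pkl}S_{il}+2h_{kil}h_{kjm}S_{lm},
\]
where $h$ is the second fundamental form. So the least eigenvalue of $S$ is a viscosity supersolution of the heat equation. Since $O_t$ is connected, it suffices to show that $S>0$ at one point of $O_t$.

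The map $y$ sends $O_t$ onto a set of full measure, and the map $x$ sends it onto the open set $\{u>\tau\}$. Hence neither $\det D^2w$ nor $\det(I-D^2w)$ vanishes identically. The function $w$ is real analytic in $\xi$ on $O_t$ \cite{F}, so their product does not vanish identically either. This completes the proof.
\end{proof}

In particular $u(\cdot,t)$ is admissible, with the same $\delta$. By Lemma \ref{comparison}, every flow with admissible initial value has the properties in Proposition \ref{existence}.

\section{Regularity at the necks}\label{necks}

Fix $m$. Let $U=u-\ell_m$, and let $z$ be the envelope of $U$. Both functions are non-negative, with zero set $K(t):=K_m(t)$. Near a point $(x_0,t_0)$ with $t_0>0$ and $x_0\in K(t_0)$, both gradients are small, so no other contact set is present. In such a neighborhood
\begin{equation}\label{zeq}
z_t=F(D^2z)-\frac\pi2\one_{\{z>0\}},
\end{equation}
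and $\Delta z\geq\frac12F(D^2z)\geq\frac\delta2$ on $\{z>0\}$. All statements below refer to such a neighborhood.

Applying the maximum principle to $z-\frac\delta{4n}|\cdot-\xi|^2$ on $\{z>0\}$ gives the usual nondegeneracy estimate:
\begin{equation}\label{nondeg}
\sup_{B_r(\xi)}z(\cdot,t)\geq\frac{\delta r^2}{4n}\qquad\text{if }\xi\notin{\rm int}\,K(t).
\end{equation}
Since $|z_t|\leq C$, it follows that for some $c>0$,
\begin{equation}\label{persist}
B_{2r}(\xi)\subset K(t_0)\quad\Longrightarrow\quad B_r(\xi)\subset K(t)\quad\text{for }|t-t_0|\leq cr^2.
\end{equation}
Equation \eqref{zeq} and the estimate \eqref{nondeg} are invariant under the rescaling
\[
z_r(\xi,t)=r^{-2}z(x_0+r\xi,\,t_0+r^2t).
\]

\begin{lem}\label{blowup}
Suppose that $K(t_0)$ has interior points and $x_0\in\pl K(t_0)$. After a rotation of $\R^n$, there is a sequence $r_k\to0$ such that $z_{r_k}\to\frac12(\xi_1)_+^2$ locally uniformly on $\R^n\times\R$.
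\end{lem}

\begin{proof}
We first show that blow-up limits do not depend on time. Let $P_r=B_r(x_0)\times(t_0-r^2,t_0+r^2)$. For $h>0$, consider $D=h^{-1}(z(\cdot,t+h)-z(\cdot,t))$. By \eqref{zeq} and \eqref{linearize},
\[
D_t-a^{ij}D_{ij}=-\frac\pi{2h}\big(\one_{\{z(t+h)>0\}}-\one_{\{z(t)>0\}}\big).
\]
The right side is non-positive where $D>0$, and non-negative where $D<0$. So $\pm D$ is a subsolution on the set where it is positive.

By convexity, $K(t_0)\cap B_{r/2}(x_0)$ contains a ball of radius comparable to $r$, for all small $r$. By \eqref{persist}, there is $\alpha>0$ such that, for $h<\alpha r^2$, the function $D$ vanishes on a cylinder
\[
B_{\alpha r}(\xi_r)\times(t_0-\alpha r^2,t_0+\alpha r^2)\subset P_r.
\]
The Krylov-Safonov growth lemma gives $\sup_{P_{\gamma r}}|D|\leq(1-\gamma)\sup_{P_r}|D|$, with $\gamma\in(0,1)$ independent of $r$ and $h$. Iterating, and letting $h\to0$, we find that $\|z_t\|_{L^\infty(P_r)}\to0$ as $r\to0$.

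Since $0\leq D^2z_r\leq I$, a sequence of rescalings converges to a convex function $W(\xi)\geq0$. It vanishes on the tangent cone $\mathcal C$ of $K(t_0)$ at $x_0$, which has interior points. By Theorem \ref{NY}, $W$ is smooth on $\{W>0\}$, and there $F(D^2W)=\pi/2$. By \eqref{nondeg}, the origin lies on the boundary of the convex set $\{W=0\}$. After a rotation, $W>0$ on $H=\{\xi_1>0\}$.

We now blow up $W$ at the origin, arguing as in \cite[Lemma 11.17]{CS}. Let $e$ be a unit vector with $-e\in{\rm int}\,\mathcal C$, and put $\varphi=\pl_eW$. By convexity, $0\leq\varphi\leq|\xi|$. Both $\varphi$ and $\xi_1$ solve the equation $F^{ij}\pl_i\pl_j\varphi=0$ in $H$. The numbers
\[
\kappa(r)=\inf_{H\cap B_r}\varphi/\xi_1\leq1
\]
increase to a limit $\kappa$ as $r\downarrow0$. We claim that $\varphi_r(\xi):=r^{-1}\varphi(r\xi)$ converges to $\kappa\xi_1$ in $H$.

The lower bound is clear. Suppose that $\varphi_r(\xi^*)\geq\kappa\xi_1^*+c$ for some $\xi^*\in H$, some $c>0$, and a sequence $r\to0$. Fix $R>2+2|\xi^*|$. The function $\varphi_r-\kappa(Rr)\xi_1$ is a non-negative solution in $H\cap B_R$, and is at least $c$ at $\xi^*$. By the Harnack inequality and Hopf's barrier, it is at least $c'\xi_1$ in $H\cap B_1$, with $c'>0$ independent of $r$. Thus $\kappa(r)\geq\kappa(Rr)+c'$ along the sequence, which is impossible. The claim follows.

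Applying the claim to a basis of vectors $e$, we see that a blow-up limit $W'$ of $W$ has $\nabla W'=\xi_1\nu$ in $H$, for a constant vector $\nu$. The Hessian is symmetric, so $W'=\frac\mu2\xi_1^2$ in $H$ for some $\mu\in[0,1]$. The convex function $W'\geq0$ vanishes on $\pl H$ and on $\mathcal C$, and hence on $\{\xi_1\leq0\}$. By \eqref{nondeg}, $\mu>0$. The equation $F(D^2W')=\pi/2$ then forces $\mu=1$. A diagonal argument completes the proof.
\end{proof}

The graph associated with $\frac12(\xi_1)_+^2$, with its horizontal part removed, is a half-plane. Its double is the plane with coordinates $(y_1,x')$, where $x'=(x_2,\dots,x_n)$. The next lemma shows that a nearby double is a smooth graph over this plane.

\begin{lem}\label{flat}
There are constants $R$ and $\eta_0$, depending only on $n$ and $\delta$, with the following property. Suppose that
\[
|z_r-\tfrac12(\xi_1)_+^2|\leq\eta_0\qquad\text{on }B_R\times[-1,1].
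\]
Then in the region $|x_1|<1$, $|(y_1,x')|<\frac12$, $|t|<\frac12$, the rescaled double is given by
\[
x_1=\pl_{y_1}f,\qquad y'=-\nabla_{x'}f,
\]
where $f(y_1,x',t)$ is a smooth solution of $f_t=\Theta(D^2f)$. Each derivative of $f$ is bounded in terms of $n$ and its order.
\end{lem}

\begin{proof}
We write $z$ and $U$ for the rescaled functions. Let $\eta$ be as in Theorem \ref{small}. Take $R=3+2/\eta$ and $\eta_0<\delta\eta^2/(4n)$. Consider points with $|x_1|\leq1$, $|x'|\leq1$ and $|t|\leq1$. By \eqref{nondeg}, $U=0$ when $x_1\leq-\eta$. Taking $\xi=x+(2/\eta)e_1$ in the inequality $U(x)\geq z(\xi)-\frac12|\xi-x|^2$, we also get $U\geq2x_1/\eta-\eta_0$.

For $0\leq y_1\leq1$, define the partial Legendre transform
\[
f(y_1,x',t)=\max_{|x_1|\leq1}\{x_1y_1-U(x_1,x',t)\}.
\]
This function is continuous, vanishes for $y_1=0$, and satisfies $|f|\leq\eta$ by the two facts just noted. For $y_1>0$ the maximum is attained at an interior point, where $\pl_1U=y_1$. That point lies outside the contact set, so $U$ is smooth there with $D^2U>0$. Hence $f$ is smooth for $y_1>0$, with $\pl_{y_1}f=x_1$, $\nabla_{x'}f=-\nabla_{x'}U$ and $f_t=-U_t$.

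The gradient graph of $f$ is obtained from that of $U$ by conjugation, followed by multiplication of the first coordinate by $i$. Thus $\Theta(D^2f)\equiv\frac\pi2-\Theta(D^2U)$ modulo $\pi$. Equality holds when $D^2U$ is diagonal, and hence for all positive definite $D^2U$ by connectedness. Therefore
\[
f_t=\Theta(D^2f)\qquad\text{for }y_1>0.
\]

Extend $f$ to be odd in $y_1$. Since $\Theta$ is odd, the equation also holds for $y_1<0$. The function $f$ is convex and Lipschitz in $y_1\geq0$, so its odd extension is differentiable in $y_1$ at $y_1=0$.

We check that $f$ is a viscosity solution across $\{y_1=0\}$. Suppose that $\phi$ is smooth and $f-\phi$ has a strict local maximum at a point $P$ of this hyperplane. For small $s>0$, the function $f+s|y_1|-\phi$ has a local maximum at a point $P_s$, and $P_s\to P$ as $s\to0$. The point $P_s$ cannot lie on the hyperplane, because of the corner of $s|y_1|$. Hence $\phi_t\leq\Theta(D^2\phi)$ at $P_s$, and so at $P$. Minima are treated in the same way. Theorem \ref{small} now gives the smoothness of $f$ and the bounds.

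Finally, $U$ is convex and vanishes at $x_1=-1$, so $\pl_1U>0$ wherever $U>0$. Thus the whole upper sheet in our region is the part of the graph of $f$ with $y_1>0$. The part with $y_1<0$ is its reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and uniqueness follow from Proposition \ref{existence} and Lemma \ref{comparison}. The parametrizations \eqref{param} are uniformly Lipschitz in $\xi$ and continuous in $t$, so $\Gamma_t$ is continuous as a current. Part (i) follows from \eqref{persist}.

For $t>0$, each of the two graphs is a continuous section of $X\to\R^n/\Lambda$. They meet exactly where $\nabla u\in M$. Over $\{u>\tau\}$, both are smooth and move by mean curvature. Along the boundary of an open neck, Lemmas \ref{blowup} and \ref{flat} show that they join to form a smooth embedded mean curvature flow.

Suppose next that the $m$-th neck is not open at any time of an interval $J\subset(0,\infty)$. Its contact sets then have measure zero. So \eqref{flow} continues to hold on $J$ if we increase the weight $b_m$, and $u(\cdot,t)$ is admissible for the new weights. By uniqueness, Proposition \ref{existence} applies to $u$ with the new weights, for which the $m$-th contact set is empty. Hence, in the interior of $J$, the function $u$ is smooth with $D^2u>0$ near the set $\{\nabla u=m\}$. This convex set is therefore a single point. The two sheets cross there transversally, since their tangent planes are the graphs of $\pm D^2u$.

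Each $t>0$ outside $\pl I_m$ lies either in $I_m$ or in the interior of such an interval $J$. Parts (ii) and (iii) follow.
\end{proof}

\section{Stability and convergence results}\label{convergence}

We write $S_tu_0$ for the flow of $u_0$ at time $t$. By Lemma \ref{comparison}, $S_t$ is an order preserving semigroup of contractions.

\begin{proof}[Proof of Theorem \ref{limit}]
\emph{The stable case.} Assume $\theta_Q<\pi/2$, and choose $C$ with $q+C\geq u_0$.The potentials $\tau$ and $q+C$ are admissible. We have $S_t\tau\geq\tau$ by definition, and $S_t(q+C)\leq q+C$ by Lemma \ref{comparison}. So $S_t\tau$ increases in $t$, $S_t(q+C)$ decreases, and
\[
S_t\tau\leq S_tu_0\leq S_t(q+C).
\]
Let $w_*\leq w^*$ be the envelopes of the two monotone limits. By Theorem \ref{NY}, each is smooth away from its contact set and satisfies
\begin{equation}\label{static}
F(D^2w)=\frac\pi2\one_{\{w>\psi\}}\qquad\text{almost everywhere.}
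\end{equation}

The contact set of any solution of \eqref{static} has positive measure. Otherwise \eqref{linearize} would give $a^{ij}(w-\hat q)_{ij}=\frac\pi2-\theta_Q>0$ almost everywhere on a torus, contradicting the maximum principle. On the other hand $a^{ij}(w^*-w_*)_{ij}\geq0$, so $w^*-w_*$ is constant. The constant is zero, because $w^*$ touches $\psi$. Therefore $S_tu_0$ converges uniformly to a potential $u_\infty$, which does not depend on $u_0$ and has at least one open neck. The gradients also converge uniformly, so $\Gamma_t\to\Gamma_\infty:=\Gamma(u_\infty)$ as currents.

The potential $u_\infty$ is admissible, and it is a stationary flow. For this flow $\Sigma$ is empty, so $\Gamma_\infty$ is smoothly immersed by Theorem \ref{main}. Its Lagrangian angle is $\pi/2$ on both sheets. It is connected, since each sheet is connected and some neck is open.

Call a neck \emph{critical} if its contact set for $u_\infty$ is non-empty but has no interior points. Suppose that no neck is critical. An empty contact set of $u_\infty$ remains empty for $S_tu_0$ when $t$ is large. An open neck remains open, by \eqref{nondeg}. Hence $\Sigma$ is bounded.

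The convergence is then smooth. Away from the contact sets this follows from Theorem \ref{NY}. At a boundary point of a contact set, Lemma \ref{blowup} provides a scale at which $u_\infty$ satisfies the hypothesis of Lemma \ref{flat} with $\eta_0/2$. Then $S_tu_0$ satisfies it with $\eta_0$ for all large $t$, which gives uniform bounds near that point. Finitely many such neighborhoods cover the boundaries of the contact sets.

If the $m$-th neck is critical, then $u_\infty$ still solves \eqref{static} after any increase of $b_m$, and its $m$-th contact set becomes empty. So, when the other weights are fixed, this neck is critical for at most one value of $b_m$. By Lemma \ref{comparison}, $u_\infty$ depends continuously on the weights, so the weights with a critical neck form a Borel set. It has measure zero by Fubini's theorem. If $N=1$, the only neck is open, and $\Gamma_\infty$ is embedded.

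\emph{The borderline case.} Assume $\theta_Q=\pi/2$. Then $q+C$ is a stationary flow for large $C$, so $\zeta=w-\hat q$ is bounded. It satisfies $\zeta_t-a^{ij}\zeta_{ij}\geq0$, so $\min\zeta(\cdot,t)$ increases to a limit $C_0$. The weak Harnack inequality on the torus, together with the Lipschitz bound for $\zeta$, shows that $\zeta\to C_0$ uniformly. Hence $\Gamma_t\to L_+-L_-$.

\emph{The unstable case.} Assume $\theta_Q>\pi/2$. Lemma \ref{comparison} gives
\[
w\geq\hat q+\min(w(\cdot,0)-\hat q)+(\theta_Q-\tfrac\pi2)t.
\]
Since $\psi-\hat q$ is bounded, $w>\psi$ after a finite time. From then on, the function $w-\hat q-(\theta_Q-\frac\pi2)t$ solves a linear uniformly parabolic equation on a torus, without lower order terms. It converges to a constant by the Harnack inequality, and the convergence is smooth by Theorem \ref{NY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgeries}]
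In case (i), $S_tu_0$ decreases in $t$, so the contact sets increase. They are empty for small $t$, and some neck is open for large $t$ by Theorem \ref{limit}. Hence each $I_m$ is either empty or of the form $(t_m,\infty)$ with $t_m>0$, and at least one is non-empty. In case (ii), $S_t\tau$ increases in $t$, so the contact sets decrease. Each $I_m$ is then of the form $(0,t_m)$, with $0\leq t_m\leq\infty$.

For (iii), choose a smooth function $u_1$ with $u_1-q$ periodic, such that
\[
D^2u_1>0,\qquad u_1(0)=\ell_0(0),\qquad\nabla u_1(0)=0,\qquad\Theta(D^2u_1(0))>\frac\pi2.
\]
Since $N=1$, every $\ell_m$ is a translate of $\ell_0$ under the periodicity, so $u_1$ is an admissible potential. Consider the smooth solution of $u_t=\Theta(D^2u)-\pi/2$ starting at $u_1$. Along it, $\min(u-\ell_0)$ has derivative $\Theta(D^2u_1(0))-\pi/2>0$ at $t=0$. So this solution agrees with $S_tu_1$ for a short time, and there are $t_1,s>0$ with $S_{t_1}u_1>\tau+s$.

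Put $u_0=\max(u_1-s,\tau)$. This potential is admissible, and its neck is open. By \eqref{persist} and Theorem \ref{main}, $\Gamma_t$ is smooth and embedded for small $t>0$. Since $|u_0-u_1|\leq s$, Lemma \ref{comparison} gives $S_{t_1}u_0>\tau$. Thus the neck has pinched off, and $\Gamma_{t_1}$ has a double point. By Theorem \ref{limit}, the neck is open again for all large $t$.
\end{proof}

\end{document}
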